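\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\se}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\cat}{{\upshape CAT(0)}}
\DeclareMathOperator{\Isom}{Is}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ad}{Ad}

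\begin{document}
\title{Schur's theorem in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a proper \cat\ space with cocompact isometry group. We prove that every finitely generated torsion group of isometries of $X$ fixes a point. There is no assumption of discreteness, bounded exponent, finite dimension or geodesic completeness. It is even enough that the words of length at most $N(X)$ in the generators have finite order.

For totally disconnected cocompact groups, we show moreover that there are no parabolic elements, and that every finite set without a common fixed point has a hyperbolic word of bounded length.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Torsion groups of isometries}
Schur proved in 1911 that a finitely generated torsion subgroup of $\GL_n(\CC)$ is finite~\cite{Schur}. In particular, such a group fixes a point in the associated symmetric space. A natural generalisation of symmetric spaces is the class of proper \cat\ spaces $X$ that are \textbf{cocompact}, meaning that the full isometry group $\Isom(X)$ acts cocompactly. Finiteness does not survive in this class: Grigorchuk's group acts faithfully on the trivalent tree. What can be asked is the following.

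\medskip
\begin{center}
\emph{Does every finitely generated torsion subgroup of $\Isom(X)$ fix a point of $X$?}
\end{center}
\medskip

The fixed point problem for torsion groups has a long history. It was solved for trees by Serre~\cite{Serre}, for finite-dimensional cube complexes by Sageev~\cite{Sageev}, and for two-dimensional complexes by Norin--Osajda--Przytycki~\cite{NOP}; for buildings, see~\cite{Parreau}, \cite{HO} and~\cite{Schillewaert}. For amenable groups, the question above is answered by the structure theory of Caprace--Monod~\cite{CM13}. For subgroups of a \emph{discrete cocompact} group, it is a question of Swenson, which was recently settled by Hou, Izeki, Ji, Karlsson and Wu~\cite{HIJKW}. Their method requires bounded exponent, together with either a proper action or a finite-dimensional space. Schillewaert~\cite{Schillewaert} then replaced bounded exponent, in finite dimension, by a linear bound for the distance to fixed sets in terms of displacement.

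In a cocompact space, none of these hypotheses is available. The exponent of a torsion group can be unbounded, even in a non-uniform lattice. The dimension can be infinite, even for minimal actions~\cite{MonodPy}. The linear bound fails as soon as there are small rotations, and it can fail for totally disconnected groups too (Example~\ref{ex:Hilbert}). We answer the question in general.

\begin{thmintro}\label{thm:Schur}
Let $X$ be a proper cocompact \cat\ space.

Then every finitely generated torsion subgroup of $\Isom(X)$ fixes a point of $X$.
\end{thmintro}

Thus compact subgroups account for all the infinite finitely generated torsion groups in $\Isom(X)$. Under additional assumptions, Schur's original conclusion is recovered.

\begin{corintro}\label{cor:Schur}
Let $X$ be a proper cocompact \cat\ space and $\Gamma<\Isom(X)$ a torsion group.
\begin{enumerate}[(i)]
\item $\Gamma$ fixes a point of $X\cup\bd X$.
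\item Every finitely generated subgroup of $\Gamma$ is residually finite.
\item If $\Gamma$ is discrete, or has finite exponent, then it is locally finite.
\end{enumerate}
\end{corintro}

For instance, an infinite finitely generated simple torsion group can only act trivially on $X$, whatever the orders of its elements.

\subsection{A uniform statement}
Breuillard~\cite{Breuillard} showed that in Schur's theorem it suffices to test words whose length is bounded in terms of $n$. The same phenomenon occurs here. A \textbf{word} in a set $S$ of isometries will always mean a product of elements of $S\cup S\inv$.

\begin{thmintro}\label{thm:uniform}
Let $X$ be a proper cocompact \cat\ space. There is an integer $N=N(X)$ with the following property.

If $S\se\Isom(X)$ is finite and all words of length at most $N$ in $S$ have finite order, then $\la S\ra$ fixes a point of $X$.
\end{thmintro}

The constant depends neither on the cardinality of $S$ nor on how far its elements move the points of $X$.

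\subsection{Totally disconnected groups}
One cannot replace ``of finite order'' by ``elliptic'' in these statements: Bass found a finitely generated group of elliptic isometries of $\RR^4$ without a common fixed point~\cite{Bass}. This difficulty, as well as the existence of parabolic isometries, turns out to be due to the identity component. We write $|g|=\inf_x d(gx,x)$ for the translation length.

\begin{thmintro}\label{thm:semisimple}
Let $X$ be a proper \cat\ space and $G<\Isom(X)$ a closed totally disconnected subgroup acting cocompactly.

Then every element of $G$ is elliptic or hyperbolic. Moreover, $g\mapsto|g|$ is locally constant on $G$ and takes only finitely many values in each bounded interval.
\end{thmintro}

Semi-simplicity is classical for discrete $G$. It was proved by Bridson for polyhedral actions~\cite{Bridson}, and by Caprace--Monod when $X$ is geodesically complete~\cite[\S6]{CM09}. In the latter case the stabilisers of points are open, which is false in general.

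\begin{thmintro}\label{thm:td}
Let $X$ and $G$ be as in Theorem~\ref{thm:semisimple}.
\begin{enumerate}[(i)]
\item A compactly generated closed subgroup of $G$ is compact or contains a hyperbolic element.
\item There is an integer $N$ such that every finite set $S\se G$ either has a common fixed point in $X$ or has a hyperbolic word of length at most $N$.
\end{enumerate}
\end{thmintro}

For general cocompact spaces, the following remains of the first assertion.

\begin{corintro}\label{cor:nonamenable}
Let $X$ be a proper cocompact \cat\ space.

Then every non-amenable closed subgroup of $\Isom(X)$ contains an element of positive translation length.
\end{corintro}

\subsection*{Location of the proofs}
Section~\ref{sec:almost} shows that a totally disconnected cocompact group always satisfies a linear bound for the distance to fixed sets, up to an additive constant. Theorem~\ref{thm:semisimple} is proved in Section~\ref{sec:semisimple}. In Section~\ref{sec:elliptic}, the linear bound is combined with the block-swap argument of~\cite{HIJKW} to give the first part of Theorem~\ref{thm:td}; the second part is obtained by applying the main theorem of~\cite{Schillewaert} in an asymptotic cone. Section~\ref{sec:general} deals with the identity component and with fixed points at infinity, by means of the structure theory of~\cite{CM09} and~\cite{CM13}. The theorems of Schillewaert and Breuillard are used only for the uniform statements, Theorems~\ref{thm:uniform} and~\ref{thm:td}(ii).

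\section{Almost fixed points}\label{sec:almost}

We refer to~\cite{BH} for the basic geometry of \cat\ spaces. If $X$ is proper, then $\Isom(X)$ is a second countable locally compact group acting properly on $X$. A subgroup fixes a point if and only if it has a bounded orbit, if and only if it is relatively compact. For a set $S$ of isometries, we put
$$d_S(x)=\sup_{s\in S}d(sx,x)\kern10mm\text{and}\kern10mm \delta_X(S)=\inf_{x\in X}d_S(x).$$

\subsection{Approximate stabilisers}
Let $X$ be a proper \cat\ space and $G<\Isom(X)$ a closed subgroup acting cocompactly. Set
$$G(x,\eps)=\{g\in G : d(gx,x)\leq\eps\}.$$

\begin{lem}\label{lem:cover}
For each $z\in X$, let $O_z<G$ be an open subgroup containing the stabiliser $G_z$. Then there are $\eps>0$ and a finite set $F\se X$ such that for every $x\in X$, there exist $h\in G$ and $z\in F$ with
$$d(hx,z)\leq 1/2\kern10mm\text{and}\kern10mm h\,G(x,\eps)\,h\inv\se O_z.$$
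\end{lem}

\begin{proof}
As $r\to0$, the compact sets $G(z,r)$ decrease to $G_z$. Hence there is $0<r_z\leq1/2$ with $G(z,3r_z)\se O_z$. Take a compact set meeting every orbit and cover it by finitely many balls $B(z,r_z)$, $z\in F$. Let $\eps=\min_{z\in F}r_z$. Given $x$, choose $h$ and $z\in F$ with $d(hx,z)\leq r_z$. Then $h\,G(x,\eps)\,h\inv=G(hx,\eps)\se G(z,3r_z)$.
\end{proof}

We shall produce open subgroups as follows. Let $K$ be a compact subgroup and $V$ a compact open subgroup of a locally compact group. Since $K\cap V$ has finite index in $K$, there are only finitely many $K$-conjugates of $V$. Their intersection $V_0$ is thus open, and $V_0K$ is a compact open subgroup with
\begin{equation}\label{eq:thicken}
K\ \se\ V_0K\ \se\ VK.
\end{equation}
In a totally disconnected group, van Dantzig's theorem provides arbitrarily small $V$.

\begin{lem}\label{lem:almost}
Assume that $G$ is totally disconnected. Then there is $\eps>0$ such that for every $x\in X$, the set $G(x,\eps)$ has a common fixed point at distance at most $1$ from $x$.
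\end{lem}

\begin{proof}
For $z\in X$, choose a compact open subgroup $V\se G(z,1/2)$ and let $O_z=V_0G_z$ as in~\eqref{eq:thicken}. The orbit $O_zz=V_0z$ contains $z$ and has circumradius at most $1/2$. Its circumcentre is therefore an $O_z$-fixed point at distance at most $1/2$ from $z$. Now apply Lemma~\ref{lem:cover}.
\end{proof}

\subsection{The distance to a fixed set}
Convexity turns Lemma~\ref{lem:almost} into an estimate at all large scales. It can be viewed as a substitute for the angle rigidity of geodesically complete spaces~\cite[\S6]{CM09}.

\begin{prop}\label{prop:gap}
Assume that $G$ is totally disconnected. There is a constant $C$ such that for every set $S\se G$ with $\Fix(S)\neq\varnothing$ and every $x\in X$,
$$d\big(x,\Fix(S)\big)\ \leq\ \max\{2,\ C\,d_S(x)\}.$$
\end{prop}

\begin{proof}
Let $C=2/\eps$, with $\eps$ as in Lemma~\ref{lem:almost}. Let $p$ be the projection of $x$ to $\Fix(S)$ and suppose that $R=d(x,p)$ exceeds both $2$ and $Cd_S(x)$. Let $y\in[p,x]$ be at distance $2$ from $p$. Since $S$ fixes $p$, convexity gives
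$$d_S(y)\leq\frac2R\,d_S(x)\leq\eps.$$
Thus $S$ fixes a point $q$ with $d(q,y)\leq1$. But then $d(x,q)\leq(R-2)+1<R$, contrary to the choice of $p$.
\end{proof}

The additive constant cannot be dispensed with.

\begin{example}\label{ex:Hilbert}
Let $X$ be the compact convex set $\{(z_n)\in\ell^2 : |z_n|\leq 2^{-n}\}$ in complex Hilbert space. The group of $2$-adic integers acts on $X$, the generator $g$ multiplying $z_n$ by $\exp(2\pi i/2^n)$ for $n\geq 1$. Then $\Fix(g)=\{0\}$, and the ratio $d(gx,x)/d(x,0)$ is arbitrarily small on the coordinate discs. Unbounded examples are obtained by taking the product with a tree.
\end{example}

\section{Semi-simplicity}\label{sec:semisimple}

In this section and in the next one, $X$ is a proper \cat\ space and $G<\Isom(X)$ is closed, totally disconnected and cocompact.

\subsection{Shadowing}
The following lemma is a known consequence of Willis' theory, compare~\cite[\S4]{CRW}. We include the short argument.

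\begin{lem}\label{lem:shadow}
For every $g\in G$ there is a compact open subgroup $U<G$ with the following property. For each $h\in gU$ there is $r\in U$ such that $h^kU=rg^kU$ for all $k\in\ZZ$.
\end{lem}

\begin{proof}
By Lemma~1 in~\cite{Willis}, there is a compact open subgroup $U$ such that $U=U_-U_+$, where
$$U_+=\bigcap_{j\geq0}g^jUg^{-j},\kern10mm U_-=\bigcap_{j\geq0}g^{-j}Ug^{j}.$$
Let $h\in gU$. We first show by induction on $n$ that there is $r_n\in U$ with $h^kU=r_ng^kU$ for $0\leq k\leq n$. Start with $r_0=1$. Given $r_n$, write $h^n=r_ng^nu_-u_+$ with $u_\pm\in U_\pm$ and put $r_{n+1}=r_ng^nu_-g^{-n}$. For $k\leq n$ we have $g^{n-k}u_-g^{k-n}\in U$. Hence $r_{n+1}\in U$, and $r_{n+1}g^kU=r_ng^kU$ for these $k$. Moreover $hU=gU=u_+gU$, so that
$$h^{n+1}U=r_ng^nu_-u_+gU=r_ng^nu_-gU=r_{n+1}g^{n+1}U.$$
This completes the induction.

The element $r'_n=h^{-n}r_{2n}g^n$ satisfies $h^kU=r'_ng^kU$ for $|k|\leq n$. Taking $k=0$ shows that $r'_n\in U$. Since $U$ is compact, the sequence $(r'_n)$ has an accumulation point $r$, which is as required.
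\end{proof}

\subsection{Perturbing an isometry}

\begin{prop}\label{prop:open}
If $g\in G$ is elliptic, respectively hyperbolic, then so is every $h$ in some neighbourhood of $g$, and $|h|=|g|$.
\end{prop}

\begin{proof}
An elliptic element lies in a compact open subgroup by~\eqref{eq:thicken}, and all elements of that subgroup are elliptic.

Let $g$ be hyperbolic with axis $A$, and pick $x\in A$. Take $U$, $h$ and $r$ as in Lemma~\ref{lem:shadow}. Then
\begin{equation}\label{eq:shadow}
d(h^kx,rg^kx)\leq\operatorname{diam}(Ux)\kern10mm\text{for all }k\in\ZZ.
\end{equation}
Hence the line $rA$ is at finite Hausdorff distance from the orbit $\la h\ra x$, and all lines $h^krA$ are at that same distance from this orbit. It follows that $h$ preserves the parallel set $\RR\times P$ of $rA$, see~\cite[II.2.14]{BH}, and that it has a bounded orbit in $P$. Thus $h$ fixes a point of $P$, which means that it preserves a line. By~\eqref{eq:shadow} we have $d(h^kx,x)/k\to|g|>0$. Therefore $h$ translates this line by $|g|$.
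\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
Let $g\in G$. By cocompactness, there are conjugates $g_n$ of $g$ and a bounded sequence $(x_n)$ in $X$ with $d(g_nx_n,x_n)\to|g|$. After extraction, $x_n\to x$ and $g_n\to g_\infty\in G$. Then $d(g_\infty x,x)=|g|$, whereas $d(g_\infty y,y)=\lim d(g_ny,y)\geq|g|$ for every $y$. Thus $g_\infty$ is semi-simple. By Proposition~\ref{prop:open}, so is $g_n$ for large $n$, and hence so is $g$.

The same proposition now shows that the translation length is locally constant. For each $T$, the elements with $|g|\leq T$ are conjugate into a fixed compact subset of $G$, on which a locally constant function takes finitely many values.
\end{proof}

\section{Groups of elliptic isometries}\label{sec:elliptic}

\subsection{Finitely generated groups}
We shall use the totally disconnected case of Theorem~A in~\cite{CM13}.

\begin{thm}[Caprace--Monod]\label{thm:CM}
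Every closed amenable subgroup $H<G$ has an open normal subgroup $R$ such that $H/R$ is virtually soluble and every finite subset of $R$ lies in a compact subgroup.\qed
\end{thm}

\begin{prop}\label{prop:elliptic}
If $\Gamma<G$ is finitely generated and consists of elliptic elements, then $\Gamma$ fixes a point.
\end{prop}

Fix $o\in X$ and write $\|g\|=d(go,o)$. Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Gamma$ containing the identity, and let $(Z_n)$ be the associated random walk. By Kingman's theorem, $\|Z_n\|/n$ converges almost surely to a constant $\ell\geq0$, the drift. The proof of the proposition consists of two lemmas. The first one uses the exchange of blocks introduced in~\cite[Lemma~3.2]{HIJKW} and developed in~\cite[\S3]{Schillewaert}.

\begin{lem}\label{lem:drift}
If $\Gamma$ consists of elliptic elements, then $\ell=0$.
\end{lem}

\begin{proof}
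If $a$ and $b$ are independent with law $\mu^{*n}$, then both $ab$ and $ba$ have law $\mu^{*2n}$. We can therefore choose $a=a_n$ and $b=b_n$ in $\Gamma$ with
$$\|a\|,\ \|b\|=\ell n+o(n)\kern10mm\text{and}\kern10mm\|ab\|,\ \|ba\|=2\ell n+o(n).$$
Consider the points $x_0=o$, $x_1=ao$, $x_2=abo$ and $x_3=abao$. Consecutive points are at distance $\ell n+o(n)$, while $d(x_0,x_2)=\|ab\|$ and $d(x_1,x_3)=\|ba\|$.

By Proposition~\ref{prop:gap}, the element $ab$ fixes a point $p$ with $d(p,o)=O(n)$. We have $d(p,x_0)=d(p,x_2)$ and $d(p,x_1)=d(p,x_3)$. Hence the largest of these four distances, say $R$, equals $d(p,x_j)$ for some $j\in\{1,2\}$. Notice that $R=O(n)$. Let $m$ be the midpoint of $[x_{j-1},x_{j+1}]$. The \cat\ inequality, applied to $x_j$ and to $p$, gives
$$d(x_j,m)^2=o(n^2)\kern10mm\text{and}\kern10mm d(p,m)^2\leq R^2-\ell^2n^2+o(n^2).$$
Since $R\leq d(p,m)+d(x_j,m)$ and $R=O(n)$, we obtain $R^2\leq R^2-\ell^2n^2+o(n^2)$. Thus $\ell=0$.
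\end{proof}

The second lemma is a version of a classical argument going back to Kesten and Guivarc'h.

\begin{lem}\label{lem:amenable}
If $\ell=0$, then the closure $H$ of $\Gamma$ is amenable.
\end{lem}

\begin{proof}
Let $V<G$ be a compact open subgroup and $U=H\cap V$. Since $G$ acts properly and cocompactly on a geodesic space, there is a compact set $Q=VQV$ such that $\|g\|\leq k$ implies $g\in Q^{k}$, for all integers $k\geq1$. If $Q$ consists of $q$ left cosets of $V$, then $Q^k$ consists of at most $q^k$ of them. As $H/U$ embeds in $G/V$, the elements $h\in H$ with $\|h\|\leq k$ represent at most $q^k$ points of $H/U$.

Let $\lambda$ be the representation of $H$ on $\ell^2(H/U)$ and let $\eta>0$. For large $n$, we have $\|Z_n\|\leq\eta n$ with probability at least $1/2$. By the Cauchy--Schwarz inequality, the law $\lambda(\mu)^n\mathbf 1_{\{U\}}$ of $Z_nU$ has $\ell^2$-norm at least $\frac12q^{-(\eta n+1)/2}$. Since $\eta$ is arbitrary, the operator $\lambda(\mu)$ has norm one. As $\mu$ charges the identity, uniform convexity shows that $\Gamma$ has almost invariant unit vectors. Their squared moduli are probability measures $\nu_j$ on $H/U$ with $\|\gamma\nu_j-\nu_j\|_1\to0$ for all $\gamma\in\Gamma$.

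Let now $H$ act continuously and affinely on a non-empty convex compact set. The compact group $U$ fixes a point $y$ there. Any cluster point of the barycentres $\sum_{hU}\nu_j(hU)\,hy$ is fixed by $\Gamma$, hence by $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elliptic}]
By the two lemmas, $H=\overline\Gamma$ is amenable. Let $R$ be as in Theorem~\ref{thm:CM}. Each element of $\Gamma$ lies in a compact subgroup of $H$, and thus has finite order in the discrete group $H/R$. The image of $\Gamma$ in $H/R$ is therefore a finitely generated virtually soluble torsion group, hence finite. So $\Gamma\cap R$ has finite index in $\Gamma$. In particular it is finitely generated, hence relatively compact. It follows that $\Gamma$ has bounded orbits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:td}(i)]
Let $H<G$ be closed, compactly generated and without hyperbolic elements. By Theorem~\ref{thm:semisimple}, it consists of elliptic elements. Choose a compact open subgroup $U<H$ and a compact symmetric generating set $Q=UQU$. There is a finite set $F$ with $Q=FU$. Then $Q^k=F^kU$ for all $k\geq1$, whence $H=\la F\ra U$. By Proposition~\ref{prop:elliptic}, the group $\la F\ra$ is relatively compact. Thus $H$ is compact.
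\end{proof}

\subsection{Short hyperbolic words}
The additive constant of Proposition~\ref{prop:gap} disappears in an asymptotic cone, and so does the possibly infinite local dimension of $X$. We can then appeal to Theorem~A of~\cite{Schillewaert}, which builds on~\cite{Izeki} and~\cite{HIJKW}.

\begin{thm}[Schillewaert]\label{thm:Sch}
Let a finitely generated group act isometrically on a complete \cat\ space $Y$ of finite geometric dimension. Assume that there is $C$ such that each element $g$ is elliptic and satisfies $d(y,\Fix(g))\leq C\,d(gy,y)$ for all $y\in Y$.

Then the group fixes a point of $Y$.\qed
\end{thm}

We also need three facts of \cat\ geometry.
\begin{enumerate}[(a)]
\item There is an integer $e$ such that all asymptotic cones of the proper cocompact space $X$ have geometric dimension at most $e$, see~\cite[Theorem~C]{Kleiner}.
\item In a complete \cat\ space of geometric dimension at most $e$, a family of bounded closed convex sets has a common point as soon as any $e+1$ of them do. For finite families this is Helly's theorem, see~\cite{Kleiner} and~\cite{Ivanov}; the general case follows by~\cite[Theorem~14]{Monod}.
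\item Every finite set $S$ of isometries of $X$ satisfies $\delta_X(S^m)\geq\frac{\sqrt m}{2}\,\delta_X(S)$ for all $m$, see~\cite[Lemma~1.7]{BF}.
\end{enumerate}

\begin{prop}\label{prop:large}
There is an integer $N_0$ such that every finite set $S\se G$ with $\delta_X(S)\geq N_0$ has a hyperbolic word of length at most $N_0$.
\end{prop}

\begin{proof}
Suppose not. By Theorem~\ref{thm:semisimple}, there are finite sets $S_n$ with $\delta_n=\delta_X(S_n)\geq n$, all of whose words of length at most $n$ are elliptic. Choose $x_n$ with $d_{S_n}(x_n)\leq2\delta_n$. Let $(Y,x)$ be the ultralimit of $(X,d/\delta_n,x_n)$ along a non-principal ultrafilter $\omega$. Each sequence $(s_n)$ with $s_n\in S_n$ defines an isometry of $Y$; let $\Sigma$ be the set of these isometries.

An element $g\in\la\Sigma\ra$ is given by a sequence $(g_n)$ of words of bounded length, which are elliptic for large $n$. Let $y=(y_n)$ be in $Y$. By Proposition~\ref{prop:gap}, the element $g_n$ fixes a point within distance $\max\{2,Cd(g_ny_n,y_n)\}$ of $y_n$. Since $\delta_n\to\infty$, it follows that $g$ fixes a point within distance $Cd(gy,y)$ of $y$. In view of~(a) and Theorem~\ref{thm:Sch}, every finite subset of $\Sigma$ has a common fixed point in $Y$.

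For $T\se S_n$, let $\rho_n(T)\in[0,\infty]$ be the distance from $x_n$ to the set $\{z : d_T(z)\leq\delta_n/2\}$. Choose $T_n$ maximising $\rho_n$ among the non-empty subsets of $S_n$ with at most $e+1$ elements. After enumerating each $T_n$, with repetitions if necessary, we obtain $e+1$ elements of $\Sigma$. These have a common fixed point, and therefore $R=\lim_\omega\rho_n(T_n)/\delta_n$ is finite. By the maximality of $T_n$, any $e+1$ of the bounded closed convex sets
$$\big\{y\in Y : d(y,x)\leq R,\ d(\sigma y,y)\leq1/2\big\}\kern10mm(\sigma\in\Sigma)$$
have a common point. By~(b), all of them contain some point $y=(y_n)$. However, by the definition of $\delta_n$, there is $s_n\in S_n$ with $d(s_ny_n,y_n)\geq\delta_n$. The element $(s_n)$ of $\Sigma$ moves $y$ by at least $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:td}(ii)]
Let $\eps$ be as in Lemma~\ref{lem:almost} and choose $m$ with $\sqrt m\,\eps/2\geq N_0$. If $S$ has no common fixed point, then $\delta_X(S)\geq\eps$, and hence $\delta_X(S^m)\geq N_0$ by~(c). Proposition~\ref{prop:large} applied to $S^m$ gives the statement with $N=mN_0$.
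\end{proof}

In symmetric spaces of non-compact type, there is a short word whose translation length is comparable to $\delta_X(S)$, provided the latter is large~\cite{BF}. This cannot be achieved in Theorem~\ref{thm:td}, even for discrete groups. The following example inserts the construction of Bass~\cite{Bass} into a lattice of the type considered by Leary--Minasyan~\cite{LM}.

\begin{example}
Identify $\RR^4$ with the quaternions and let $\Lambda=\ZZ^4$. The unit quaternions $a=(3+4i)/5$ and $b=(3+4j)/5$ freely generate a free group: up to real scalars, they are the squares of $1-2i$ and $1-2j$, which are free modulo scalars~\cite{LPS}. Let
$$\Gamma=\big\la\,\Lambda,s,t\ \big|\ svs\inv=av,\ \ tvt\inv=bv\ \ (v\in5\Lambda)\,\big\ra,$$
where $av$ and $bv$ are products of quaternions. This group acts on $\RR^4$, with $\Lambda$ acting by translations and $s,t$ by left multiplication by $a,b$. It also acts vertex-transitively on its locally finite Bass--Serre tree $T$, with $\Lambda$ the stabiliser of a vertex $x$. Hence it acts properly and cocompactly on $X=\RR^4\times T$.

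Let $v\in\Lambda$ be a unit vector and $S_n=\{s,\ v^ntv^{-n}\}$. Considering the factor $\RR^4$, we find $\delta_X(S_n)\geq n/\sqrt5$. On the other hand, the linear part of a reduced word of length $m\geq1$ in $S_n$ is the multiplication by a quaternion different from $1$. Such a word therefore fixes a point of $\RR^4$, and it moves $x$ by at most $m$. Its translation length on $X$ is thus at most $m$, for every $n$.
\end{example}

\section{General cocompact spaces}\label{sec:general}

From now on, $X$ is a proper cocompact \cat\ space and $G=\Isom(X)$. We shall repeatedly use that a subgroup of index at most $m$ in $\la S\ra$ is generated by words of length at most $2m-1$ in $S$.

\subsection{Torsion in Lie groups}
The effective form of Schur's theorem proved by Breuillard~\cite[\S3]{Breuillard} reads as follows. For each $n$ there is $B(n)$ such that every finite subset of $\GL_n(\CC)$ generating an infinite group has a word of infinite order and of length at most $B(n)$.

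\begin{lem}\label{lem:Lie}
Let $L$ be a Lie group with finitely many components. There is $N_L$ such that a finite set $S\se L$ generates a finite group whenever its words of length at most $N_L$ have finite order.
\end{lem}

\begin{proof}
Let $m=[L:L^\circ]$ and $N_L=(2m-1)B(\dim L)$, where we may assume $B(\dim L)\geq 1$. The group $\Gamma_0=\la S\ra\cap L^\circ$ is generated by words of length at most $2m-1$ in $S$, so $\Ad(\Gamma_0)$ is finite. The kernel of $\Ad$ on $L^\circ$ is central. Thus the centre of $\Gamma_0$ has finite index, which implies that $[\Gamma_0,\Gamma_0]$ is finite. The abelianisation of $\Gamma_0$ is generated by finitely many torsion elements. Hence $\Gamma_0$ is finite, and so is $\la S\ra$.
\end{proof}

\begin{prop}\label{prop:almost}
There is $N_1$ with the following property. If $S\se G$ is finite, $\delta_X(S)=0$, and the words of length at most $N_1$ in $S$ have finite order, then $S$ has a common fixed point.
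\end{prop}

\begin{proof}
For $z\in X$, the image of $G_z$ in $G/G^\circ$ lies in a compact open subgroup by~\eqref{eq:thicken}. Let $O_z<G$ be the preimage of that subgroup. It is almost connected, and hence has a compact normal subgroup $W_z$ such that $L_z=O_z/W_z$ is a Lie group with finitely many components~\cite[4.6]{MZ}. Let $F$ be given by Lemma~\ref{lem:cover} and put $N_1=\max_{z\in F}N_{L_z}$.

Since $\delta_X(S)=0$, we may assume after conjugating that $S\se O_z$ for some $z\in F$. The image of $\la S\ra$ in $L_z$ is finite by Lemma~\ref{lem:Lie}. Thus $\la S\ra$ is relatively compact.
\end{proof}

\subsection{Removing fixed points at infinity}
We recall the facts about transverse spaces that we need from~\cite[\S3.1]{CM13}. For $\xi\in\bd X$, the \textbf{transverse space} $X_\xi$ is the separated completion of the set of rays pointing to $\xi$, for the pseudometric
\begin{equation}\label{eq:transverse}
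d_\xi(r,r')=\lim_{t\to\infty}d\big(r(t),r'(t+c)\big),
\end{equation}
where $c$ is such that $r(t)$ and $r'(t+c)$ lie on the same horosphere about $\xi$. It is a complete \cat\ space on which the stabiliser of $\xi$ acts, and there is an equivariant $1$-Lipschitz map $X\to X_\xi$. A sequence $(\xi_1,\ldots,\xi_k)$ is \textbf{refining} if $\xi_1\in\bd X$ and $\xi_{i+1}\in\bd X_{\xi_1,\ldots,\xi_i}$. Since $X$ is proper and cocompact, Proposition~3.3 of~\cite{CM13} shows that all the iterated transverse spaces are proper and that the length of refining sequences is bounded. It also shows that a cocompact group fixing a refining sequence acts cocompactly on the corresponding transverse space.

\begin{lem}\label{lem:transverse}
Let $S\se G$ be a finite set of torsion elements fixing a refining sequence $(\xi_1,\ldots,\xi_k)$ and a point of $X_{\xi_1,\ldots,\xi_k}$. Then $\delta_X(S)=0$.
\end{lem}

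\begin{proof}
By induction, it is enough to check that $\delta_Y(S)\leq\delta_{Y_\xi}(S)$ whenever $S$ acts on a complete \cat\ space $Y$ by isometries of finite order fixing $\xi\in\bd Y$. Such isometries preserve each horosphere about $\xi$. Hence, for every ray $r$ pointing to $\xi$, formula~\eqref{eq:transverse} gives $d_\xi(sr,r)=\lim_t d(sr(t),r(t))$ for all $s\in S$. The inequality follows because $S$ is finite and the rays are dense in $Y_\xi$.
\end{proof}

Choose once and for all a $G$-fixed refining sequence $(\xi_1,\ldots,\xi_k)$ of maximal length $k\geq0$, and let $X'=X_{\xi_1,\ldots,\xi_k}$. Then $G$ acts cocompactly on the proper space $X'$ and fixes no point of $\bd X'$. The Tits boundary of $X'$ is finite-dimensional by~\cite[Theorem~C]{Kleiner}. Under these hypotheses, Theorem~1.6 and Addendum~1.8 of~\cite{CM09} provide a non-empty closed convex $\Isom(X')$-invariant subset $Z\se X'$ and a splitting
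$$Z\ \cong\ \RR^n\times X_1\times\cdots\times X_p\times Y$$
such that $\Isom(Z)$ has an open subgroup of finite index
\begin{equation}\label{eq:splitting}
\Isom(\RR^n)\times L_1\times\cdots\times L_p\times D
\end{equation}
acting componentwise. Here each $L_i$ is a Lie group with finitely many components whose identity component is simple and centre-free, and $D$ is totally disconnected. Some factors may be trivial. We write $L=\Isom(\RR^n)\times L_1\times\cdots\times L_p$ and denote by $\pi\colon G\to\Isom(Z)$ the action on $Z$.

Since $Z$ is cocompact, each factor in~\eqref{eq:splitting} is a closed cocompact group of isometries of the corresponding factor of $Z$. In particular, Sections~\ref{sec:semisimple} and~\ref{sec:elliptic} apply to the action of $D$ on $Y$.

\subsection{Fixed points for torsion groups}

\begin{proof}[Proof of Theorems~\ref{thm:Schur} and~\ref{thm:uniform}]
Let $m$ be the index of $L\times D$ in $\Isom(Z)$, and let $N_D$ be the constant of Theorem~\ref{thm:td}(ii) for $D$. Put
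$$N=\max\big\{1,\ N_1,\ (2m-1)N_L,\ (2m-1)N_D\big\}.$$
Let $S\se G$ be finite, assume that its words of length at most $N$ have finite order, and set $\Gamma=\la S\ra$.

The group $\Gamma_0=\pi(\Gamma)\cap(L\times D)$ is generated by a finite set $S_0$ of words of length at most $2m-1$ in $\pi(S)$. The words of length at most $\max\{N_L,N_D\}$ in $S_0$ have finite order. By Lemma~\ref{lem:Lie}, the projection of $\Gamma_0$ to $L$ is finite. By Theorem~\ref{thm:td}(ii), its projection to $D$ fixes a point of $Y$. Hence $\Gamma_0$ has bounded orbits in $Z$, and so does its finite index overgroup $\pi(\Gamma)$. Thus $\Gamma$ fixes a point of $Z\se X'$. Lemma~\ref{lem:transverse} yields $\delta_X(S)=0$, and Proposition~\ref{prop:almost} shows that $\Gamma$ fixes a point of $X$.

This proves Theorem~\ref{thm:uniform}, and hence Theorem~\ref{thm:Schur}. For the latter alone, one can use Proposition~\ref{prop:elliptic} in place of Theorem~\ref{thm:td}(ii), and Schur's theorem in place of Breuillard's in Lemma~\ref{lem:Lie}.
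\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Schur}]
By Theorem~\ref{thm:Schur}, the fixed sets of the finitely generated subgroups of $\Gamma$ form a filtering family of non-empty closed subsets of the compact space $X\cup\bd X$. This gives~(i).

A finitely generated subgroup $\Lambda<\Gamma$ lies in a compact group. By the Peter--Weyl theorem, its finite-dimensional unitary representations separate points, and by Schur's theorem they have finite image. This gives~(ii).

If $\Gamma$ is discrete, then $\Lambda$ is discrete and relatively compact, hence finite. If $\Gamma$ has finite exponent, then $\Lambda$ is finite by~(ii) and the solution of the restricted Burnside problem~\cite{Zelmanov}.
\end{proof}

\subsection{Non-amenable subgroups}
A \textbf{refined flat} of a space is a flat, possibly a point, in one of its iterated transverse spaces. Corollary~G of~\cite{CM13}, one half of which is the Adams--Ballmann theorem~\cite{AB}, states that a closed group of isometries of a proper cocompact \cat\ space is amenable exactly when it preserves a refined flat.

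\begin{proof}[Proof of Corollary~\ref{cor:nonamenable}]
Let $H<G$ be closed, with $|h|=0$ for all $h\in H$. We must show that $H$ is amenable. The map $X\to X'$ and the projection $X'\to Z$ are equivariant and $1$-Lipschitz. Hence the elements of $H_0=\pi(H)\cap(L\times D)$ have translation length zero on each factor of $Z$. We claim that the projection of $H_0$ to each factor of~\eqref{eq:splitting} has amenable closure.

This is clear for $\Isom(\RR^n)$. In $D$, the closure has no hyperbolic element by Theorem~\ref{thm:semisimple}. By Theorem~\ref{thm:td}(i), it is then a directed union of compact open subgroups, and so it is amenable. Let finally $g\in L_i$ have translation length zero on $X_i$. Since $L_i$ acts properly and cocompactly, $g^j$ has length $o(|j|)$ with respect to a compact generating set. Therefore $\|\Ad(g^j)\|=e^{o(|j|)}$, and all eigenvalues of $\Ad(g)$ have modulus one. A subgroup of $\GL_r(\RR)$ whose elements all have this property is conjugate into a block triangular group with orthogonal diagonal blocks~\cite{CG}. Such a block triangular group is amenable, and $\Ad$ is proper on $L_i$. The claim follows.

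Consequently the closure of $\pi(H)$ in $\Isom(Z)$ is amenable, so $H$ preserves a refined flat of $Z$. Since $Z$ is closed and convex in $X'$, each iterated transverse space of $Z$ embeds isometrically and equivariantly in the corresponding one of $X'$. Thus $H$ preserves a refined flat of $X'$, hence of $X$. It is therefore amenable.
\end{proof}

\end{document}
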